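\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coroll}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\D{{\mathcal D}}
\def\pa{\partial}
\def\htau{\hat\tau}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\begin{document}

\begin{center}
{\bf\Large Positive semi-classical moment functionals\\[3pt]
which are not limits of Hermitian matrix integrals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip
\hrule
\begin{center}{\bf Abstract}\end{center}
The planar loop equations of a multi-matrix model define semi-classical moment functionals in noncommuting variables. We show that a positive functional of this kind need not come from random matrices. There is a confining quartic potential whose trace is nonnegative on Hermitian matrices of every size, and whose loop equations have a positive solution of negative energy. Thus loop equations, factorization and positivity, the ingredients of the matrix bootstrap, do not characterize large $N$ limits. No algorithmically generated list of further inequalities removes all the spurious solutions. The proof combines the theorem ${\rm MIP}^*={\rm RE}$ with a construction of solutions over an arbitrary tracial von Neumann algebra.

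\medskip\noindent
Keywords: moment functionals, semi-classical functionals, loop equations, multi-matrix models, Connes embedding
\medskip
\hrule

\section{Introduction}
A linear functional $\L$ on $\C[x]$ is called semi-classical if it obeys a first order distributional equation with polynomial coefficients. The simplest instance is
\[
\L(p')=\L(V'p),\qquad p\in\C[x],
\]
with $V$ a polynomial. The weight ${\rm e}^{-V}$ on a suitable contour gives a solution, and the basic theorem of the subject says that these solutions span all the others \cite{MS,MR}. Bertola \cite{Ber} proved the corresponding theorem for the bilinear functionals of the two-matrix model, with weight ${\rm e}^{-V_1(x)-V_2(y)+xy}$. Eynard \cite{Ey} showed that, at finite size, the solutions of the loop equations of the one-matrix model are also integrals over contours.

A general multi-matrix model is a measure
\begin{equation}
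\mathcal Z_N^{-1}\,{\rm e}^{-N\,{\rm Tr}\,V(X_1,\dots,X_n)}\,{\rm d}X_1\cdots{\rm d}X_n \label{model}
\end{equation}
on $N\times N$ Hermitian matrices, where $V$ is a noncommutative polynomial. It has no associated biorthogonal polynomials, but the distributional equations survive. For $N\to\infty$, when expectations of products of traces factorize, they become the {\em planar loop equations} (or Schwinger--Dyson equations)
\begin{equation}
(\L\otimes\L)(\pa_ip)=\L(p\,\D_iV),\qquad i=1,\dots,n, \label{loop}
\end{equation}
in the notation of Section \ref{defs}. Hermiticity of the matrices becomes the positivity condition $\L(p^*p)\ge0$. The problem of integral representation then reads:
\begin{quote}
Is every positive solution of (\ref{loop}) a limit of Hermitian matrix integrals?
\end{quote}
One must allow the measure (\ref{model}) to be restricted to a subset, since for one matrix the filling fractions are already free parameters. We will allow any probability measure at all.

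The answer is yes for one matrix. It is also yes for small perturbations of the Gaussian potential \cite{GM1} and for convex potentials \cite{GS1}, where the solution is unique under suitable norm bounds. For nonconvex potentials, solutions have been obtained from limits of matrices \cite{GM2,JLS}. The question matters for the {\em matrix bootstrap} \cite{AK,Lin,KZ}, which studies unsolved models by imposing only (\ref{loop}) and positivity. Kazakov and Zheng \cite{KZ} justified that method for one matrix. To our knowledge the general question has been open.

We prove that the answer is no, already for a quartic potential (Theorem \ref{main}). The starting point is the negative solution of Connes' embedding problem by Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}: there are positive tracial functionals which cannot be approximated by matrices. This settles the zero temperature version of the question, in which one only minimizes $\L(V)$ (compare \cite{KS}). It gives no solution of (\ref{loop}), however. Adding free semicircular noise to such a functional yields equations like (\ref{loop}), with $\D_iV$ replaced by operators that have no reason to be polynomials \cite{V1}. The existence proofs for nonconvex potentials use the entropy of matrices, which is unavailable here.

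Our main work is therefore a construction of exact solutions (Theorem \ref{constr}). To given variables we add six auxiliary ones, whose potential keeps them near the generators of a product of two nonamenable groups. The given variables are made to commute approximately with the auxiliary ones. Nonamenability then makes all thermal fluctuations small, while the part lying in the commutant does not fluctuate at all. That part solves a zero temperature problem and may be taken in any tracial algebra.

The paper is organized as follows. Section \ref{defs} contains the definitions, the result of \cite{JNVWY}, and an integration by parts formula for free Brownian motion. In Section \ref{functionals} we state the theorems, construct the functionals and draw two consequences. Section \ref{concl} lists the cases that remain open.

\section{Definitions and first properties}\label{defs}
Let $\mathcal P=\C\langle x_1,\dots,x_n\rangle$, with $x_i^*=x_i$. For a monomial $p$ put
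\[
\pa_ip=\sum_{p=p'x_ip''}p'\otimes p'',\qquad \D_ip=\sum_{p=p'x_ip''}p''p' .
\]
The same formulas apply to polynomials with coefficients in an algebra. We write $\tr=\frac1N{\rm Tr}$. A {\em tracial algebra} is a von Neumann algebra with a faithful normal tracial state, always denoted by $\tau$.

\begin{definition}\rm
A {\em moment functional} is a linear map $\L:\mathcal P\to\C$ with $\L(1)=1$ and $\L(pq)=\L(qp)$. It is called
\begin{itemize}
\item {\em positive} if $\L(p^*p)\ge0$ for all $p$, and there is an $r$ such that $|\L(p)|\le r^{\deg p}$ for all monomials;
\item {\em semi-classical}, with potential $V=V^*\in\mathcal P$, if (\ref{loop}) holds for all $p$;
\item {\em matricial} if it is a pointwise limit of functionals $p\mapsto\int\tr p(X)\,{\rm d}\mu(X)$, where each $\mu$ is a probability measure on $n$-tuples of Hermitian matrices of some size.
\end{itemize}
The potential is {\em confining} if $\tr V(X)\ge c\sum_i\tr X_i^4-C$ for Hermitian matrices of all sizes, with $c>0$.
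\end{definition}

The role of Favard's theorem is played by the Gelfand--Naimark--Segal construction. The positive functionals with a given $r$ are exactly the {\em laws} $p\mapsto\tau(p(X))$ of self-adjoint tuples of norm at most $r$ in tracial algebras. They form a compact convex set for pointwise convergence. The semi-classical functionals with a given potential, and the matricial ones, are closed subsets.

By an {\em involution} we mean a self-adjoint operator with square $1$.

\begin{theorem}[Ji, Natarajan, Vidick, Wright, Yuen \cite{JNVWY}]\label{mip}
There is an algorithm which associates to each Turing machine a self-adjoint noncommutative polynomial $u$ of degree at most two, with rational coefficients, such that:
\begin{itemize}
\item[(a)] if the machine halts, $\tr u(\sigma)\le-1$ for some tuple $\sigma$ of matrix involutions;
\item[(b)] if it does not halt, $\tr u(\sigma)\ge1$ for every such tuple.
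\end{itemize}
For some machine in case (b) there is a tuple $\sigma$ of involutions in a tracial algebra with $\tau(u(\sigma))\le-1$.
\end{theorem}

This is a rephrasing of their result. They construct a game which has a perfect finite-dimensional tracial strategy in case (a), and quantum value at most $1/2$ in case (b). Write the measurement operators as $\Pi=(1+\sigma)/2$, and let $\ell$ be the self-adjoint quadratic polynomial whose trace is the probability of losing. Then $u$ is $8\ell-1$ plus a large multiple of the sum, over all measurements, of $(1-\sum\Pi)^2$. The penalty suffices because projections whose sum is close to $1$ in $L^2$ are close to a projective measurement \cite{KPS}. If the last assertion failed, case (b) would be equivalent to the absence of a positive functional with $\L(u)\le-1$ on involutions. By compactness and Tarski's decision procedure that absence has a finite certificate, and the halting problem would be decidable.

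\subsection{Free Brownian calculus}
Let $M$ be a tracial algebra. Let $\M$ be its free product with the algebra of $n$ freely independent free Brownian motions $B_j(s)$, $0\le s\le1$. Denote by $E_s$ the conditional expectation onto the algebra generated by $M$ and the motions up to time $s$, and put $f^\circ=f-E_0f$. For tuples we write $\langle f,f'\rangle=\sum_i\tau(f_i^*f_i')$, with norm $\|\cdot\|_2$. An unmarked norm is the operator norm.

Let $\M^e=\M\,\bar\otimes\,\M^{op}$, with trace $\htau=\tau\otimes\tau$. Let $M^e\subset\M^e$ be the norm closure of the algebraic tensor product $M\otimes M^{op}$. We write $E_s$ also for $E_s\otimes E_s$, and set
\[
(a\otimes b)\#f=afb,\qquad \overline{a\otimes b}=b^*\otimes a^*,\qquad (a\otimes b)^\flat=b\otimes a,\qquad \ad a=a\otimes1-1\otimes a .
\]
A matrix $K$ over $\M^e$ is {\em real} if $\overline{K_{ij}}=K_{ij}$ and {\em symmetric} if $K_{ij}^\flat=K_{ji}$. A real symmetric matrix is self-adjoint. The Hessian $(\pa_j\D_ip)$ of a self-adjoint polynomial is real and symmetric.

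A {\em derivation} is a linear map $\delta$ into $\M^e$ with $\delta(af)=(a\otimes1)\delta f+(1\otimes f)\delta a$. Examples are $\pa_i$ and $\ad$. Every derivation satisfies
\begin{equation}
\delta[a,f]=(\ad a)\,\delta f-(\ad f)\,\delta a. \label{comm}
\end{equation}

On the algebra generated by $M$ and the $B_i(r)$, let $\nabla_{s,j}$ be the derivation which vanishes on $M$ and sends $B_i(r)$ to $\delta_{ij}1_{s<r}\,1\otimes1$. We regard $\nabla_sf$ as a row vector, so that $\nabla_s$ of an $n$-tuple is a square matrix. Let $\DD$ be the completion of this algebra for the norm
\[
|f|=\|E_0f\|+\mathop{\rm ess\,sup}_s\|\nabla_sf\| ,
\]
and let $\DD^\circ$ be the kernel of $E_0$ in $\DD$. The next lemma is the calculus of Biane and Speicher \cite{BS}, with $M$ as initial algebra.

\begin{lemma}\label{calculus}
The space $\DD$ is a $*$-subalgebra of $\M$ with bounded multiplication, and $\|f^\circ\|\le3n|f^\circ|$. Moreover:
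\begin{itemize}
\item[(i)] For $f\in\DD^\circ$ and $f'\in\DD$,
\[
\tau(f^*f')=\sum_j\int_0^1\htau\big((E_s\nabla_{s,j}f)^*\,\nabla_{s,j}f'\big)\,{\rm d}s .
\]
\item[(ii)] The operator $T=\int_0^1E_r\,{\rm d}r$ preserves $\DD^\circ$, and $\nabla_sTf=\int_s^1E_r\nabla_sf\,{\rm d}r$.
\item[(iii)] The action $\#$ extends to an action of $M^e$ on $\DD^\circ$, with $\nabla(K\#f)=K\nabla f$. It commutes with $T$ and is a $*$-representation for the inner product of $L^2(\M)$.
\end{itemize}
\end{lemma}
{\bf Proof.} An element of the generating algebra is a finite sum of Wick products $:\!m_0B(h_1)m_1\cdots B(h_k)m_k\!:$, where $m_l\in M$ and the $h_l$ are step functions in $\mathfrak h=L^2([0,1],\C^n)$. These products identify $L^2(\M)$ with
\[
\bigoplus_{k\ge0}L^2(M)\otimes\big(\mathfrak h\otimes L^2(M)\big)^{\otimes k}.
\]
The expectation $E_r$ truncates all the $h_l$ to $[0,r]$. The derivation $\nabla_s$ sends the product above to
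\[
\sum_lh_l(s)\ :\!m_0\cdots m_{l-1}\!:\ \otimes\ :\!m_l\cdots m_k\!:\ .
\]
In particular $\nabla$ is closable. Splitting $[0,1]^k$ according to which time is the largest gives (i), and also the Clark--Ocone formula
\[
f^\circ=\sum_j\int_0^1(E_s\nabla_{s,j}f)\#{\rm d}B_j(s).
\]
For adapted $A_s$ one has $\|\int A_s\#{\rm d}B_j\|\le2\sqrt2\,(\int\|A_s\|^2{\rm d}s)^{1/2}$ \cite[Theorem 3.2.1]{BS}. This proves $\|f^\circ\|\le3n|f^\circ|$, and the Leibniz rule then bounds products.

For (ii), note that $\nabla_sE_rf=1_{s<r}E_r\nabla_sf$, and that for a Wick product the Riemann sums for $Tf$ converge in $\DD$. Statement (iii) is immediate for algebraic tensors $K$, and extends because $|K\#f|\le\|K\|\,|f|$ on $\DD^\circ$. Q.E.D.

\medskip
The constants in the lemma do not depend on $M$. Note that in (iii) we do not let $M^e$ act on $M$ itself, where the action is in general unbounded.

Equation (\ref{fixed}) below is the optimality condition for F\"ollmer's drift \cite{Fo}. Such control problems were used for free entropy in \cite{BCG,Da2}. We need to deduce an integration by parts formula from it without using matrices.

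\begin{proposition}\label{ibp}
Let $H$ be a real, positive, invertible $n\times n$ matrix over $M^e$. Let $Y,F\in\DD^n$ be self-adjoint tuples with
\begin{equation}
Y=H^{-1/2}\#B(1)-H^{-1}\#TF^\circ . \label{fixed}
\end{equation}
Suppose that $\nabla_sF=K\nabla_sY$, where $K$ is a self-adjoint matrix over $\M^e$ and $\|H^{-1}\|\,\|K\|\le\frac14$. Then $\nabla_sY$ is invertible with bounded inverse. For every polynomial $f$ in $Y$ with coefficients in $M$,
\[
\htau(\pa f/\pa Y_i)=\tau(\xi_if),\qquad \xi=H\#Y+F^\circ .
\]
\end{proposition}
{\bf Proof.} On matrices over $\M^e$ consider the operator
\[
\Lambda_sJ=J+H^{-1}\int_s^1E_r(KJ)\,{\rm d}r .
\]
It differs from the identity by at most $\frac14$, both for the operator norm and for the $L^2$ norm. Let $J_s=\Lambda_s^{-1}1$, so that $\|J_s-1\|\le\frac13$, and let $Z_s=E_s(KJ_s)$. Applying $\nabla_s$ to (\ref{fixed}) gives
\[
\nabla_sY=J_sH^{-1/2},\qquad
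E_s\nabla_s\xi=\big(H-(1-s)Z_s+Z_s\big)H^{-1/2}=(H+sZ_s)H^{-1/2}.
\]

Take the adjoint of $\Lambda_sJ_s=1$, multiply on the right by $KJ_s$ and apply $E_s$. The result is
\[
Z_s=E_s(J_s^*KJ_s)+\int_s^1E_s\big(E_r(KJ_s)^*H^{-1}E_r(KJ_s)\big)\,{\rm d}r ,
\]
so $Z_s$ is self-adjoint.

Next, $\Lambda_s(J_{s'}-J_s)=H^{-1}\int_s^{s'}E_r(KJ_{s'})\,{\rm d}r$. Since $r\mapsto E_r$ is strongly continuous on $L^2$, the function $J_s$ is Lipschitz and differentiable in $L^2$, with $\Lambda_sJ_s'=H^{-1}Z_s$. The operator $\Lambda_s$ commutes with right multiplication by $H^{-1}Z_s$, because this matrix is fixed by every $E_r$ with $r\ge s$. Hence $J_s'=J_sH^{-1}Z_s$, and
\[
\int_0^1\nabla_sY\,(E_s\nabla_s\xi)^*\,{\rm d}s=\int_0^1J_s(1+sH^{-1}Z_s)\,{\rm d}s=\int_0^1(sJ_s)'\,{\rm d}s=J_1=1 .
\]
The formula follows from Lemma \ref{calculus}(i) and the chain rule $\nabla_sf=\sum_k(\pa f/\pa Y_k)\nabla_sY_k$. Q.E.D.

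\section{Semi-classical functionals which are not matricial}\label{functionals}
Consider a polynomial in $m$ variables
\[
W(z)=\sum_{k=1}^mh(z_k)+w(z_1,\dots,z_m),
\]
with $h$ real and $w$ self-adjoint. For a polynomial $p$, let $\|p\|_\rho$ be the sum of the moduli of its coefficients, weighted by $\rho^{\rm degree}$. We impose

\medskip\noindent
{\bf Assumption ($\mathcal A$).} There is $\rho>0$ with $\min\{h'(\rho),-h'(-\rho)\}>\max_k\|\D_kw\|_\rho$.

\medskip\noindent
Put $n=m+6$ and, for $t>0$,
\begin{align}
V_t={}&\frac1{t^4}\Big(\sum_{i\le6}(x_i^2-1)^2-\sum_{i\le3<j\le6}[x_i,x_j]^2\Big)\nonumber\\
&-\frac1{t^2}\sum_{i\le6<k}[x_i,x_k]^2+W(x_7,\dots,x_n).\label{Vt}
\end{align}
The difference $V_t-W$ is quartic and is a sum of Hermitian squares.

\begin{theorem}\label{constr}
Under Assumption ($\mathcal A$) there are $t_0,C>0$, depending only on $h,w,\rho$, with the following property. Let $0<t<t_0$, and let $z_1,\dots,z_m$ be self-adjoint elements of norm at most $\rho$ in any tracial algebra $A$. Then there is a positive semi-classical functional $\L$ with potential $V_t$ such that
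\[
\L(W)\le\tau(W(z))+Ct,\qquad \L(V_t)\le\tau(W(z))+\frac n2+Ct .
\]
It is the law of a tuple with $\|X_i\|\le1+Ct$ for $i\le6$ and $\|X_i\|\le\rho+Ct$ for $i>6$. If $A$ is a matrix algebra, $\L$ can be taken matricial. For rational data, $t_0$ and $C$ can be computed.
\end{theorem}

This theorem does not depend on Theorem \ref{mip}. Together they give our main result.

\begin{theorem}\label{main}
There is a confining potential $V$ of degree four, with rational coefficients, such that:
\begin{itemize}
\item[(i)] $\tr V(X)\ge0$ for all tuples $X$ of Hermitian matrices of all sizes;
\item[(ii)] some positive semi-classical functional $\L$ with potential $V$ has $\L(V)\le-1$.
\end{itemize}
In particular $\L$ is not matricial.
\end{theorem}
{\bf Proof.} Take $u$ and $\sigma$ as in the last assertion of Theorem \ref{mip}, in $m$ variables. Put
\[
h(z)=\lambda(z^2-1)^2,\qquad w=nu,\qquad\rho=2 .
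\]
Assumption ($\mathcal A$) holds for large rational $\lambda$.

Given Hermitian matrices $z_k$, let $\sigma_k'={\rm sgn}\,z_k$ (with ${\rm sgn}\,0=1$) and $\epsilon^2=\sum_k\tr(z_k^2-1)^2$. Then $\|z-\sigma'\|_2\le\epsilon$. As $u$ is quadratic, $|\tr u(z)-\tr u(\sigma')|\le c(\epsilon+\epsilon^2)$ with $c=2\|u\|_1$. Therefore
\[
\tr W(z)\ge\lambda\epsilon^2+n-nc(\epsilon+\epsilon^2)\ge0
\]
once $\lambda\ge nc+nc^2/4$. This gives (i) for $V=V_t$, and $V_t$ is confining.

On the other hand $\tau(W(\sigma))\le-n$. For small rational $t$, Theorem \ref{constr} provides $\L$ with $\L(V_t)\le-n/2+Ct\le-1$. Q.E.D.

\medskip
We now prove Theorem \ref{constr}. Throughout, $t$ is small, and the constants in the estimates depend only on $h,w,\rho$ unless stated otherwise. They all come from finite sums and geometric series, so they are computable.

\subsection{The background and its grading}
Let
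\[
\Gamma=(\Z_2*\Z_2*\Z_2)\times(\Z_2*\Z_2*\Z_2),
\]
with generators $g_1,g_2,g_3$ in the first factor and $g_4,g_5,g_6$ in the second. Put $g_i=1$ for $i>6$. We use the calculus of Section \ref{defs} with $M=A\,\bar\otimes\,L\Gamma$, where $L\Gamma$ is the group von Neumann algebra.

Give the elements of $A\gamma$ the {\em grade} $\gamma\in\Gamma$, and give $B_i(s)$ the grade $g_i$. The grade of a product is the ordered product of the grades.

A monomial whose grade is not $1$ has trace zero. Indeed, its trace is a sum over noncrossing pairings of the Brownian factors. Each term is evaluated by repeatedly replacing an adjacent pair $B_i(s)\,a\,B_j(s')$, $a\in M$, with $\delta_{ij}\min(s,s')\tau(a)$. This vanishes unless the piece removed has grade $1$. At the end there remains the trace of an element of $M$, which also vanishes unless its grade is $1$.

Thus $L^2(\M)$ is the orthogonal sum of its homogeneous subspaces. Grades multiply under products and are inverted by the adjoint. They are preserved by each $E_s$, since the range of $E_s$ is spanned by homogeneous elements. In particular,
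\begin{equation}
f\ \text{of grade}\ g_i\quad\Longrightarrow\quad E_0f\in Ag_i\quad\text{and}\quad E_0[g_i,f]=0. \label{grade}
\end{equation}
If $x_i$ is given the grade $g_i$, every monomial of $V_t$ has grade $1$, and $\D_iV_t$ has grade $g_i$.

For $i\le6$ put $d_i=\ad g_i$ and $e_i=g_i\otimes1+1\otimes g_i$. These are self-adjoint elements of $M^e$. Let $D$ be the rectangular matrix which sends $(y_1,\dots,y_n)$ to the list
\[
e_iy_i\ \ (i\le6),\qquad d_iy_j-d_jy_i\ \ (i\le3<j\le6),\qquad d_iy_k\ \ (i\le6<k),\qquad \sum_{i\le6}d_iy_i .
\]
Define
\[
H=2D^*D,\qquad \Delta=\sum_{i\le6}d_i^2,\qquad \kappa=6-4\sqrt2>0 .
\]

\begin{lemma}\label{gap}
We have $2\kappa\le\Delta\le24$ and $H\ge2\kappa$. The matrix $H$ is real. The matrices $H$, $H^{-1}$ and $H^{-1/2}$ preserve the space of tuples in $(\DD^\circ)^n$ whose $i$-th entry has grade $g_i$.
\end{lemma}
{\bf Proof.} Write $\Delta=\Delta'+\Delta''$, the sums over $i\le3$ and over $3<i\le6$. We have $d_i^2=2-2g_i\otimes g_i$. The elements $g_i\otimes g_i$, $i\le3$, have the same law as $g_1,g_2,g_3$. By Kesten's formula for the $3$-regular tree \cite{Ke}, their sum has norm $2\sqrt2$. Hence $\Delta'\ge\kappa$, and likewise $\Delta''\ge\kappa$. The upper bound follows from $d_i^2\le4$.

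Let the $y_i$ be vectors in a faithful representation of $M^e$. Put $\chi'=\sum_{i\le3}d_iy_i$ and $\chi''=\sum_{3<j\le6}d_jy_j$. Since $d_i$ commutes with $d_j$ for $i\le3<j\le6$,
\[
\sum_{i\le3<j\le6}\|d_iy_j-d_jy_i\|^2=\sum_{3<j\le6}\langle y_j,\Delta'y_j\rangle+\sum_{i\le3}\langle y_i,\Delta''y_i\rangle-2\,{\rm Re}\langle\chi',\chi''\rangle .
\]
The last row of $D$ contributes $\|\chi'+\chi''\|^2$, which cancels the mixed term. The rows $d_iy_k$ contribute $\sum_{k>6}\langle y_k,\Delta y_k\rangle$. So $D^*D\ge\kappa$.

The bar operation changes each row of $D$ at most by a sign, so $H$ is real. On a tuple of grades $(g_i)$, the four kinds of rows give the grades $1$, $g_ig_j$, $g_i$ and $1$, and $D^*$ returns the grades $(g_i)$. Finally, $H^{-1}$ and $H^{-1/2}$ are norm limits of real polynomials in $H$. Q.E.D.

\subsection{The fluctuations}
We look for the solution in the form
\begin{equation}
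X_i=g_i+t^2(\nu_ig_i+Y_i)\quad(i\le6),\qquad X_i=\nu_i+tY_i\quad(i>6). \label{ansatz}
\end{equation}
Here $\nu\in A^n$ and $Y\in\M^n$ are self-adjoint tuples. We keep $\|\nu_i\|\le\rho+1$ and $Y$ in a fixed bounded set. Let $t_i=t^2$ for $i\le6$ and $t_i=t$ for $i>6$.

The function $\tau(V_t(X))$ is invariant under unitary conjugation of $X$. We remove this degeneracy by the method of Faddeev and Popov \cite{FP}. Put
\[
\chi=\frac1{t^2}\sum_{i\le6}[g_i,X_i]=\sum_{i\le6}d_i\#Y_i,\qquad P=\sum_{i\le6}d_i\ad X_i=\Delta+O(t^2).
\]
By Lemma \ref{gap}, $\|1-P/24\|\le1-\kappa/24$. So $P^{-1}$ and $\log P$ are power series in $1-P/24$. The gauge fixed action is
\[
\mathcal S=\tau(V_t(X))+\|\chi\|_2^2-\htau(\log P).
\]
It is real because $\overline P=P$. Its gradient $\Xi$ with respect to $X$ is the self-adjoint tuple determined by
\begin{align}
\sum_i\tau(\Xi_iv_i)={}&\sum_i\tau\big(\D_iV_t(X)\,v_i\big)-\frac2{t^2}\,\tau\Big(\chi\sum_{i\le6}[g_i,v_i]\Big)\nonumber\\
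&-\htau\Big(P^{-1}\sum_{i\le6}d_i\ad v_i\Big),\qquad v\in\M^n.\label{Xi}
\end{align}

Since $A$ commutes with $\Gamma$, substituting (\ref{ansatz}) gives
\begin{align*}
t^{-2}(X_i^2-1)&=2\nu_i+e_i\#Y_i+O(t^2),&&i\le6,\\
t^{-2}[X_i,X_j]&=d_i\#Y_j-d_j\#Y_i+O(t^2),&&i\le3<j\le6,\\
t^{-1}[X_i,X_k]&=d_i\#Y_k+O(t),&&i\le6<k.
\end{align*}
Hence $\mathcal S=\frac12\langle Y,H\#Y\rangle+U(\nu,Y)$, where
\begin{equation}
U=\tau(W_0(\nu))+8\sum_{i\le6}\tau(\nu_ig_iY_i)+t\,\tau(R)-\htau(\log P). \label{U}
\end{equation}
Here $W_0(\nu)=4\sum_{i\le6}\nu_i^2+W(\nu_7,\dots,\nu_n)$, and $R$ is a fixed self-adjoint polynomial in $t,\nu,g,Y$. Let $F(\nu,Y)$ be the gradient of $U$ with respect to $Y$, so that
\begin{equation}
t_i\,\Xi_i=(H\#Y)_i+F_i . \label{XiF}
\end{equation}

\begin{lemma}\label{force}
If $Y\in\DD^n$, then $F\in\DD^n$ and $\nabla F=K\nabla Y$ with $K=K(\nu,Y)$ self-adjoint. Both $\|K\|$ and the Lipschitz constant of $K$ in $(\nu,Y)$, for operator norms, are $O(t)$. If each $Y_i$ has grade $g_i$, so does $F_i$.
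\end{lemma}
{\bf Proof.} For the polynomial terms of (\ref{U}) the contribution to $K$ is the Hessian of $tR$, which has the stated properties.

For the last term put $Q_i=P^{-1}d_i$ and $q_i=({\rm id}\otimes\tau)Q_i$, $i\le6$. Since $\overline{Q_i}=-Q_i$, the gradient of $\htau(\log P)$ with respect to $X_i$ is $q_i+q_i^*$. Define a bilinear operation by
\[
(a\otimes b)\diamond(a'\otimes b')=\tau(bb')\,a\otimes a' .
\]
We claim that $\|Q\diamond Q'\|\le\|Q\|\,\|Q'\|$. Write $Q=\sum a_\alpha\otimes b_\alpha$ and $Q'=\sum a'_\alpha\otimes b_\alpha^*$, with the $b_\alpha$ orthonormal in $L^2(\M)$. Then $Q\diamond Q'=\sum a_\alpha\otimes a'_\alpha$. By the Cauchy--Schwarz inequality its norm is at most
\[
\Big\|\sum a_\alpha a_\alpha^*\Big\|^{1/2}\,\Big\|\sum a'_\alpha a_\alpha'^*\Big\|^{1/2}.
\]
The two sums are $({\rm id}\otimes\tau)(QQ^*)$ and $({\rm id}\otimes\tau)(Q'Q'^*)$, which proves the claim.

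In the first tensor factor, $P$ contains $X_j$ only through the term $d_j(X_j\otimes1)$. With $P_1=1-P/24$, the Leibniz rule therefore gives
\[
\nabla({\rm id}\otimes\tau)(P_1^kd_i)=-\frac1{24}\sum_{j\le6}\ \sum_{a+b=k-1}\big(P_1^ad_j\diamond P_1^bd_i\big)\nabla X_j .
\]
By the claim we may sum over $k$. So $q_i\in\DD$ and
\[
\nabla q_i=-t^2\sum_{j\le6}(Q_j\diamond Q_i)\nabla Y_j .
\]
The matrix $(Q_j\diamond Q_i)$ is symmetric, bounded, and Lipschitz in $(\nu,Y)$. The term $q_i^*$ contributes its conjugate, so the sum is real and symmetric.

It remains to check the grades. The tensors $a\otimes b$ with $a,b$ of mutually inverse grades span an algebra, which contains $P$. For such a tensor,
\[
({\rm id}\otimes\tau)\big((a\otimes b)d_i\big)=\tau(b)\,ag_i-\tau(g_ib)\,a
\]
has grade $g_i$. Hence $q_i$ has grade $g_i$. So do $\D_iV_t(X)$ and $[g_i,\chi]$, and therefore $\Xi_i$. Now use (\ref{XiF}) and the computation of grades in Lemma \ref{gap}. Q.E.D.

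\begin{proposition}\label{fluct}
For each $\nu$ there is a self-adjoint tuple $Y(\nu)\in(\DD^\circ)^n$ which solves (\ref{fixed}) with $F=F(\nu,Y)$. It is Lipschitz in $\nu$, its $i$-th entry has grade $g_i$, and in $\DD^n$
\begin{equation}
Y(\nu)=H^{-1/2}\#B(1)+O(t),\qquad F^\circ=O(t). \label{small}
\end{equation}
Let $X$ be given by (\ref{ansatz}), and let $\DD_X$ be the closure in $\DD$ of the polynomials in $X$ with coefficients in $M$. The derivations $\pa_i=\pa/\pa X_i$ extend continuously to $\DD_X$, and
\begin{equation}
\htau(\pa_if)=\tau(\Xi_i^\circ f),\qquad f\in\DD_X. \label{relative}
\end{equation}
\end{proposition}
{\bf Proof.} Consider the self-adjoint tuples in $(\DD^\circ)^n$ of grades $(g_i)$ which lie within distance $1$ of $H^{-1/2}\#B(1)$. They form a complete metric space, bounded in operator norm by Lemma \ref{calculus}.

On this space $\nabla F^\circ=K\nabla Y$. By Lemma \ref{force}, $F^\circ$ has norm $O(t)$ in $\DD^n$, and its Lipschitz constant in $(\nu,Y)$ is $O(t)$. By Lemmas \ref{calculus} and \ref{gap}, the right side of (\ref{fixed}) is then a contraction of the space into itself. Its fixed point is Lipschitz in $\nu$ and satisfies (\ref{small}).

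Proposition \ref{ibp} applies. Together with (\ref{XiF}) and $\pa/\pa Y_i=t_i\pa_i$, it gives (\ref{relative}) for polynomials. The row $(t_i\pa_if)_i$ equals $\nabla_sf\,(\nabla_sY)^{-1}$, so the $\pa_i$ are well defined and bounded for the norm of $\DD$. Q.E.D.

\subsection{The choice of the background}
Equation (\ref{relative}) contains $\Xi_i^\circ$, whereas we need $\Xi_i$. So we must make $E_0\Xi_i$ small.

Let $G(\nu)\in A^n$ be the gradient of $U(\nu,Y)$ with respect to $\nu$ at fixed $Y$, evaluated at $Y=Y(\nu)$. It is Lipschitz in $\nu$. Since $H$ does not depend on $\nu$, it is also the gradient of $\mathcal S$ with respect to $\nu$. By (\ref{grade}) we have $E_0\Xi_i\in Ag_i$. The chain rule in (\ref{ansatz}) therefore gives
\begin{equation}
E_0\Xi_i=t^{-2}G_ig_i\quad(i\le6),\qquad E_0\Xi_i=G_i\qu(i>6). \label{tadpole}
\end{equation}
On the other hand, (\ref{U}) and $E_0Y=0$ give, in operator norm,
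\begin{equation}
G_i(\nu)=\D_iW_0(\nu)+O(t). \label{Gapprox}
\end{equation}

\begin{proposition}\label{background}
There is a sequence $\nu^{(l)}$ with $\|\nu_i^{(l)}\|\le\rho$ such that
\[
\|G(\nu^{(l)})\|_2\to0,\qquad \tau(W_0(\nu^{(l)}))\le\tau(W(z))+O(t).
\]
\end{proposition}
{\bf Proof.} We first show that $G$ is the gradient of a bounded function. Put
\[
\mathcal F(\nu)=U(\nu,Y)+\tfrac12\langle F^\circ,H^{-1}\#TF^\circ\rangle,\qquad Y=Y(\nu),\quad F=F(\nu,Y(\nu)).
\]
Change $\nu$ to $\nu'$, with $\|\nu'-\nu\|=\epsilon$, and let $Y',F'$ be the new values. They differ from $Y,F$ by $O(\epsilon)$. The first term changes by
\[
\langle G,\nu'-\nu\rangle+\langle F,Y'-Y\rangle+O(\epsilon^2).
\]
The operator $H^{-1}\#T$ is symmetric by Lemma \ref{calculus}(iii). By (\ref{fixed}), the second term therefore changes by
\[
\langle F^\circ,H^{-1}\#T(F'^\circ-F^\circ)\rangle+O(\epsilon^2)=-\langle F,Y'-Y\rangle+O(\epsilon^2).
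\]
So $G$ is the gradient of $\mathcal F$. Moreover, by (\ref{U}) and (\ref{small}),
\begin{equation}
\mathcal F(\nu)=\tau(W_0(\nu))-\htau(\log\Delta)+O(t). \label{Fapprox}
\end{equation}

Now solve ${\rm d}\nu/{\rm d}\theta=-G(\nu)$ in $A^n$, starting from $(0,\dots,0,z_1,\dots,z_m)$. We claim that the solution stays in the set where all $\|\nu_i\|\le\rho$.

Put $c=\min\{h'(\rho),-h'(-\rho)\}$. For small $\epsilon>0$ the function $x-\epsilon h'(x)$ is increasing on $[-\rho,\rho]$, so its modulus there is at most $\rho-\epsilon c$. Suppose that $\nu(\theta)$ lies in the set. For $i>6$, (\ref{Gapprox}) gives
\[
\|\nu_i(\theta+\epsilon)\|\le\rho-\epsilon\big(c-\max_k\|\D_kw\|_\rho-O(t)\big)+o(\epsilon),
\]
which is less than $\rho$ by Assumption ($\mathcal A$). For $i\le6$ the same argument applies with $4x^2$ in place of $h$ and without $w$. This proves the claim, and so the solution exists for all $\theta\ge0$.

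Along it ${\rm d}\mathcal F/{\rm d}\theta=-\|G\|_2^2$. As $\mathcal F$ is bounded, $\|G\|_2$ tends to zero along a sequence of times. The last inequality of the proposition follows from (\ref{Fapprox}) and the decrease of $\mathcal F$. Q.E.D.

\subsection{The loop equations}
The two gauge fixing terms in (\ref{Xi}) must still be removed. They cancel when the test polynomial has scalar coefficients. This is the identity of Slavnov and Taylor \cite{Sl,Ta}, which we prove in the present setting.

\begin{proposition}\label{ST}
Let $X$ be as in Proposition \ref{fluct}. For every $p\in\mathcal P$ and every $k$,
\[
\big|\htau(\pa_kp(X))-\tau\big(p(X)\,\D_kV_t(X)\big)\big|\le C(p,t)\,\|G(\nu)\|_2 ,
\]
with a constant independent of $\nu$.
\end{proposition}
{\bf Proof.} We may assume that $p$ is a monomial. Each $X_i$ has grade $g_i$. If $p$ does not have grade $g_k$, both terms on the left vanish. So assume that it does, and put $b_i=\delta_{ik}\,p(X)$.

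Let $\mathcal E$ be the Banach space of elements of $\DD_X\cap\DD^\circ$ of grade $1$. By (\ref{grade}) it contains $\sum_{i\le6}[g_i,b_i]$. For the same reason it is preserved by the operators
\[
\varphi\mapsto\sum_{i\le6}[g_i,[X_i,\varphi]],\qquad\varphi\mapsto\Delta\#\varphi .
\]
They differ by $O(t^2)$ in norm. The second is invertible on $\mathcal E$, since $\|1-\Delta/24\|<1$ and Lemma \ref{calculus}(iii) applies. So the first is invertible as well, uniformly in $\nu$. Hence there is $\varphi\in\mathcal E$, bounded uniformly in $\nu$, such that
\begin{equation}
v_i:=b_i-[X_i,\varphi]\quad(1\le i\le n)\qquad\text{satisfy}\qquad\sum_{i\le6}[g_i,v_i]=0. \label{slice}
\end{equation}
We apply (\ref{relative}) to $v_i$ and sum over $i$:
\begin{equation}
\sum_i\htau(\pa_iv_i)=\sum_i\tau(\Xi_iv_i)-\sum_i\tau\big((E_0\Xi_i)v_i\big). \label{sum}
\end{equation}

Consider on $\DD_X$ the derivation $\delta f=\sum_i(\pa_if)\ad X_i$. It vanishes on $M$ and agrees with $\ad$ on each $X_i$. By (\ref{comm}) and $\htau(\ad\varphi)=0$, the left side of (\ref{sum}) is
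\[
\htau(\pa_kp(X))-\htau(\delta\varphi).
\]

We evaluate $\sum_i\tau(\Xi_iv_i)$ from the three terms of (\ref{Xi}). The first equals $\tau(p(X)\D_kV_t(X))$, because $\sum_i[\D_iV_t,x_i]=0$ in $\mathcal P$. The second vanishes by (\ref{slice}).

For the third, note that the derivation $\delta-\ad$ vanishes on every $X_i$, and hence on every $b_i$. So by (\ref{comm})
\[
(\delta-\ad)v_i=-(\ad X_i)(\delta\varphi-\ad\varphi).
\]
Applying $\delta$ to (\ref{slice}) gives $\sum_{i\le6}d_i\,\delta v_i=0$. Consequently
\[
\sum_{i\le6}d_i\ad v_i=P\,(\delta\varphi-\ad\varphi),
\]
and the third term of (\ref{Xi}) equals $-\htau(\delta\varphi)$.

Thus $\htau(\delta\varphi)$ cancels from (\ref{sum}), which becomes
\[
\htau(\pa_kp(X))-\tau\big(p(X)\D_kV_t(X)\big)=-\sum_i\tau\big((E_0\Xi_i)v_i\big).
\]
The estimate follows from (\ref{tadpole}). Q.E.D.

\medskip\noindent
{\bf Proof of Theorem \ref{constr}.} Fix $t$, and let $X^{(l)}$ be the tuples associated with the sequence of Proposition \ref{background}. They satisfy the stated norm bounds, so their laws have a limit point $\L$. It is positive, and it is semi-classical by Proposition \ref{ST}.

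By (\ref{ansatz}), $\tau(W(X^{(l)}))\le\tau(W_0(\nu^{(l)}))+O(t)$. By (\ref{small}), $\langle Y,H\#Y\rangle=n+O(t)$. Hence (\ref{U}) gives
\[
\tau(V_t(X^{(l)}))\le\mathcal S+\htau(\log P)=\tau(W_0(\nu^{(l)}))+\frac n2+O(t).
\]
Both inequalities of the theorem now follow from Proposition \ref{background}.

Finally let $A$ be a matrix algebra. Since $\Gamma$ is residually finite, $M$ embeds in a tracial ultraproduct of matrix algebras. This property passes to free products \cite{V2}, and so to $\M$. The laws of the $X^{(l)}$ are then matricial, and so is $\L$. Q.E.D.

\subsection{Two consequences}
The first says that the moments of some of the variables in a solution can be prescribed arbitrarily, up to any given accuracy.

\begin{coroll}\label{dense}
Let $m\ge2$. Every positive functional in $m$ variables is a pointwise limit of restrictions to $x_7,\dots,x_{m+6}$ of positive semi-classical functionals with confining potentials.
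\end{coroll}
{\bf Proof.} Let the functional be the law of $z$. Adding a small free semicircular tuple makes the free Fisher information finite \cite{V1}, and then the tuple generates a factor \cite{Da1}. So we may assume that $z$ generates a factor.

Choose $\max_k\|z_k\|<\rho<r$. The law of $z$ is an extreme point of the compact convex set of laws with bound $r$. By Choquet's lemma, any neighborhood of it in this set contains a slice
\[
\{\L':\ \L'(w)\le\tau(w(z))+\epsilon\},\qquad w=w^*,\quad\epsilon>0 .
\]
Take $h(x)=(x/\rho)^{2j}$ with $j$ large. Then Assumption ($\mathcal A$) holds, $V_t$ is confining, and $\sum_k\tau(h(z_k))<\epsilon/2$. For small $t$ the functional of Theorem \ref{constr} has $\L(w)\le\L(W)\le\tau(w(z))+\epsilon$, so its restriction lies in the slice. Q.E.D.

\medskip
One might hope to exclude the spurious solutions by adding constraints to the bootstrap. This cannot be done effectively. By a {\em test} we mean a non-strict polynomial inequality, with rational coefficients, in the real and imaginary parts of finitely many moments.

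\begin{coroll}\label{norepair}
There is no algorithm which, given a confining quartic potential $V$ with rational coefficients, enumerates a sequence of tests with the following property: a positive semi-classical functional with potential $V$ and bound $r=3$ passes all the tests if and only if it is matricial.
\end{coroll}
{\bf Proof.} Given a Turing machine, take $u$ from Theorem \ref{mip} and compute $V$ as in the proof of Theorem \ref{main}, with $Ct\le1$. If the machine halts, Theorem \ref{constr} gives a matricial positive solution with bound $3$ and $\L(V)\le-1$. If it does not halt, every matricial functional has $\L(V)\ge0$.

Suppose that the algorithm exists. Consider the conditions which say that $\L$ is a positive moment functional with bound $3$, satisfies (\ref{loop}), passes all the tests, and has $\L(V)\le-1$. They form an enumerable list of closed semialgebraic conditions on a compact product of discs. The list is inconsistent exactly when the machine does not halt. By compactness a finite sublist is then inconsistent, and Tarski's procedure detects this. The halting problem would thus be decidable. Q.E.D.

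\begin{remark}\rm
Equation (\ref{loop}) says that the $\D_iV(X)$ are the conjugate variables of $X$ in the sense of \cite{V1}. By \cite{Da1}, Theorem \ref{main} therefore gives a ${\rm II}_1$ factor whose generators have cubic polynomials as conjugate variables, and which does not embed in a tracial ultraproduct of matrix algebras. For small perturbations of the Gaussian potential the solution generates a free group factor \cite{GS2}. The factor obtained here does not even embed in one.
\end{remark}

\section{Conclusion}\label{concl}
In one variable, and for the bilinear functionals of \cite{Ber}, the distributional equations force an integral representation. For planar multi-matrix models, positive solutions need not be represented by Hermitian matrices. For the potential of Theorem \ref{main}, no order of the bootstrap can prove that the mean energy exceeds $-1$, although the energy of every matrix configuration is nonnegative.

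Several cases are not covered. The polynomial $u$ comes from \cite{JNVWY} and has a very large number of variables, and we know no small explicit example. We have not treated two matrices with a general polynomial interaction. Our proof uses a grading by a nonamenable group, which two self-adjoint generators cannot carry. We also do not know whether the six auxiliary variables are needed, that is, whether the loop equations of $\beta W$ itself have a non-matricial solution for large $\beta$. Finally, Theorem \ref{main} concerns positive measures on Hermitian matrices. It leaves open whether these functionals are limits of integrals over complex cycles, with complex weights.

\end{document}
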